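\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thIntro}{Theorem}
\newtheorem{coroIntro}[thIntro]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Nich}{\mathfrak{B}}
\newcommand{\one}{\boldsymbol{1}}
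\newcommand{\id}{\mathrm{id}}
\newcommand{\Cmix}{\mathrm{C}_{\mathrm{mix}}}
\newcommand{\Hmix}{\mathrm{H}_{\mathrm{mix}}}

\title{\bf Unobstructed deformations of mixed associators\\ over Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cC$ be the tensor category of modules over a finite Nichols algebra in a unitary fusion category $\cC_0$. We prove that the deformation complex of any finite $\cC$-module category inflated from $\cC_0$ is a homotopy abelian dg Lie algebra. All obstructions therefore vanish, although the third cohomology need not. It follows that the indecomposable semisimple $\cC$-module categories are parametrized by finitely many vector spaces, each taken modulo a finite group. For an arbitrary Nichols algebra over a finite group, we prove that every invariant Hochschild 2-class integrates to a Hopf 2-cocycle. This solves the existence problem for cleft objects in the lifting method, without using a presentation of the algebra. We deduce that all liftings are cocycle deformations whenever no minimal relation has the Yetter--Drinfeld type of a generator. The proofs rest on a filtration of the quantum shuffle algebra, obtained from Hodge theory, whose associated graded is again a Nichols algebra.
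\end{abstract}

\tableofcontents

\section{Introduction}

A module category $\cM$ over a monoidal category $\cC$ comes with an action $\rhd$ and a {\em mixed associator}
\[ m_{X,Y,M} : X \rhd (Y \rhd M) \to (X \otimes Y) \rhd M . \]
Faitg, Gainutdinov, Schweigert and Willprecht \cite{FGSW} introduced a complex $\Cmix^\bullet(\cM)$ which governs the deformations of $m$ when $\rhd$ is kept fixed. Infinitesimal deformations are classified by $\Hmix^2(\cM)$ and obstructions lie in $\Hmix^3(\cM)$. Their main theorem computes these spaces as relative Ext groups.

To obtain actual module categories one must also solve a non-linear problem: which classes in $\Hmix^2(\cM)$ can be integrated? The criterion in \cite{FGSW} is the vanishing of $\Hmix^3(\cM)$. Over Sweedler's Hopf algebra they find that the indecomposable semisimple module categories form two affine lines, obtained by deforming two basic ones, and they ask how general this picture is \cite[\S 5.3]{FGSW}.

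\smallskip

The same problem is central in the classification of pointed Hopf algebras. Let $V$ be a Yetter--Drinfeld module over a finite group $G$, with Nichols algebra $\Nich(V)$. The strategy of \cite{AAGMV}, which builds on \cite{Mas}, is to construct the Hopf algebras with associated graded $\Nich(V)\#\CC G$ as cocycle deformations. For this one deforms the relations of $\Nich(V)$ by $G$-invariant scalars, and one has to show that the resulting algebras, the {\em cleft objects}, do not collapse. This was done for finite-dimensional Nichols algebras of diagonal type in \cite{AG}, and for particular Nichols algebras over non-abelian groups, see e.g.\ \cite{GM,GV,HV}. These proofs use an explicit list of relations. So do the classifications of module categories in \cite{EO,Mom,NSS}.

\smallskip

In this paper we show that there are no obstructions, for a reason common to all Nichols algebras. The ground field is $\CC$. Let $\cC_0$ be a unitary fusion category and let $V$ be an object of its Drinfeld center $\mathcal{Z}(\cC_0)$ such that $\Nich(V)$ is finite, i.e.\ has finitely many non-zero homogeneous components. The modules over $\Nich(V)$ in $\cC_0$ form a finite tensor category $\cC$. It contains $\cC_0$ and has a forgetful tensor functor to $\cC_0$. The representation categories of a finite-dimensional Hopf algebra $\Nich(V)\#\CC G$ and of its dual are both of this form.

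The pullback of a $\cC_0$-module category along the forgetful functor is called its {\em inflation}. A dg Lie algebra is {\em homotopy abelian} if it is quasi-isomorphic to one with zero bracket.

\begin{thIntro}\label{introMod} {\em (Thms.\,\ref{thmMix} and \ref{thmClass})}
Let $\cM$ be the inflation of a finite $\cC_0$-module category, not necessarily exact.
\begin{enumerate}
\item There is a family of mixed associators $m^y$ on $\cM$, polynomial in $y \in \Hmix^2(\cM)$, whose derivative at $0$ in the direction $y$ represents $y$. Up to equivalences trivial on $\cC_0$, it contains exactly once each mixed associator which extends the given one on $\cC_0$.
\item For every $y$, the dg Lie algebra $\Cmix^\bullet(\cM,m^y)[1]$ is homotopy abelian, and the dimensions of its cohomology spaces do not depend on $y$. Every finite order deformation of $m^y$ lifts to all orders.
\item The equivalence classes of indecomposable semisimple $\cC$-module categories are in bijection with
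\[ \bigsqcup_{\cM_0}\ \Hmix^2(\cM)\big/\Aut_{\cC_0}(\cM_0). \]
Here $\cM_0$ runs through the finitely many indecomposable semisimple $\cC_0$-module categories, $\cM$ is its inflation, and the finite group $\Aut_{\cC_0}(\cM_0)$ acts linearly.
\end{enumerate}
\end{thIntro}

For Hopf algebras no finiteness is needed. Let $V$ be a finite-dimensional Yetter--Drinfeld module over a finite group $G$. Write $\Nich(V)=T(V)/I$ and let
\[ R=\bigoplus_{n\geq 2}R_n=I/(VI+IV) \]
be the space of minimal relations. The dual of $R_n$ is the degree $n$ part of $\mathrm{H}^2(\Nich(V),\CC)$.

\begin{thIntro}\label{introCoc} {\em (Thm.\,\ref{thmCoc})}
For every family $\lambda=(\lambda_n)$ of $G$-invariant linear forms on the spaces $R_n$, there is a Hopf 2-cocycle $\sigma_\lambda$ on $\Nich(V)\#\CC G$ whose degree $n$ component is the sum of a Hochschild cocycle representing $\lambda_n$ and of a polynomial in $\lambda_2,\ldots,\lambda_{n-1}$.
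\end{thIntro}

Thus the cleft objects sought in \cite{AAGMV} exist for all values of the parameters. This includes Nichols algebras whose relations, or even whose dimension, are unknown. We draw two consequences.

\begin{coroIntro}\label{introLift} {\em (Thm.\,\ref{thmLift})}
Assume that there is no non-zero morphism of Yetter--Drinfeld modules $R\to V$. Then every pointed Hopf algebra whose associated graded Hopf algebra for the coradical filtration is $\Nich(V)\#\CC G$ is a cocycle deformation of $\Nich(V)\#\CC G$.
\end{coroIntro}

The hypothesis is a linear condition on the relations. It is the criterion used in \cite{AKM} for the rigidity of Nichols algebras, and it holds for the finite-dimensional ones of diagonal type. So Cor.\,\ref{introLift} extends the main theorem of \cite{AG} beyond diagonal type.

\begin{coroIntro}\label{introBetti} {\em (Cor.\,\ref{corBetti})}
Assume that $H=\Nich(V)\#\CC G$ is finite-dimensional and let $\sigma$ be a Hopf 2-cocycle on $H$ which is trivial on $G$. Then $\dim \mathrm{H}^n(H^\sigma,\CC)=\dim \mathrm{H}^n(H,\CC)$ for all $n$, and the Gerstenhaber bracket on $\mathrm{H}^\bullet(H^\sigma,\CC)$ is zero.
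\end{coroIntro}

The vanishing of the bracket was known for Taft algebras and quantum elementary abelian groups \cite{KW}. The variety of cocycle deformations was studied by invariant theory in \cite{Meir}.

\smallskip

All these results follow from one statement about braided Hopf algebras. In \S\ref{secComplex} we attach a dg Lie algebra $\fg(A)$ to a graded Hopf algebra $A$ in a braided category $\cB$ and to a lax braided functor $\Gamma:\cB\to\mathrm{vect}_\CC$. Its Maurer--Cartan elements are the twists of $A$.

\begin{thIntro}\label{introCore} {\em (Thm.\,\ref{thmCore})}
If $\cB$ is a unitary braided fusion category, then $\fg(\Nich(V))$ is homotopy abelian for every $V\in\cB$ and every $\Gamma$.
\end{thIntro}

Here is the idea of the proof. The Nichols algebra lies in the quantum shuffle algebra $S(V)$, where all cohomology classes of degree at least 2 become trivial. We show that $S(V)$ has a filtration, starting with $\Nich(V)$, such that these classes already die at the first step and $\gr S(V)$ is again a Nichols algebra. This allows us to trade a class of $\Nich(V)$ for a class {\em of smaller cohomological degree} of a larger Nichols algebra, compatibly with the first non-zero $L_\infty$ operation. After finitely many trades all classes are generators, and for generators the vanishing is immediate.

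The filtration comes from geometry. Kapranov and Schechtman \cite{KS}, following \cite{BFS} for small quantum groups, identified graded Hopf algebras with factorizable perverse sheaves on the symmetric powers of $\CC$. We transport Saito's weight filtration \cite{Sai2} through their dictionary. It is the analogue for $S(V)$ of the Jantzen filtration, as interpreted in \cite{BB}. The principle that weights force higher operations to vanish goes back to \cite{DGMS}. Our contributions are the filtration theorem of \S\ref{secWeight}, the induction of \S\ref{secCore} and their applications.

\begin{remark}
We do not prove unobstructedness for all exact module categories over all finite tensor categories. The method covers the categories $\cC$ above and the module categories $(\cM,m^y)$, which include all the semisimple ones. We also do not decide whether the hypothesis of Cor.\,\ref{introLift} is automatic when $\Nich(V)$ is finite-dimensional.
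\end{remark}

\noindent\textbf{Conventions.} For tensor categories we follow \cite{EGNO}. Three gradings occur besides the cohomological {\em degree}. From now on the grading of a Hopf algebra is called the {\em length}, the index of our filtration is called the {\em level}, and {\em weight} always has its Hodge-theoretic meaning.

\section{Twists of braided Hopf algebras}\label{secComplex}

This section sets up the deformation problem and collects the facts on dg Lie algebras that we use. Until the end of \S\ref{secCore}, $\cB$ is a unitary braided fusion category with braiding $c$.

\subsection{Nichols algebras}

By a {\em graded Hopf algebra} we mean a Hopf algebra $A=\bigoplus_{n\geq0}A_n$ with $A_n\in\cB$ and $A_0=\one$. We write $\bar A=\bigoplus_{n\geq1}A_n$, and $P(A)$ for the primitive part. The reduced cobar complex $\Omega(A)$ has the term $\bar A^{\otimes q}$ in degree $q\geq 1$. Its differential is the alternating sum of the reduced coproducts.

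For $V\in\cB$ there are two Hopf algebra structures on $\bigoplus_nV^{\otimes n}$. The tensor algebra $T(V)$ is free as an algebra. The quantum shuffle algebra $S(V)$ is cofree as a connected coalgebra, with deconcatenation as coproduct. The identity of $V$ extends to a Hopf algebra morphism $T(V)\to S(V)$, whose image is the {\em Nichols algebra} $\Nich(V)$. It is generated by $V$ and satisfies $P(\Nich(V))=V$; see \cite{AS,KS}. The same definitions apply when $V$ is a graded object with components in positive lengths.

\begin{lemma}\label{lemRec}
If a graded Hopf algebra $A$ satisfies $\bar A=P\oplus\bar A^2$ with $P=P(A)$, then $A\cong\Nich(P)$.
\end{lemma}
\begin{proof}
The inclusion of $P$ extends to a Hopf algebra morphism $T(P)\to A$, which is surjective by induction on the length. The projection $\bar A\to P$ extends to a coalgebra morphism $A\to S(P)$. It is multiplicative, by cofreeness, because the projection kills $\bar A^2$. It is injective because it is injective on primitives. The composite $T(P)\to S(P)$ is the identity on $P$, so $A$ is the image of the canonical morphism.
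\end{proof}

\subsection{The deformation complex}

A {\em coefficient functor} is a linear lax braided monoidal functor $\Gamma:\cB\to\mathrm{vect}_\CC$. Thus there are natural, associative and unital products $\Gamma(Z)\otimes\Gamma(Z')\to\Gamma(Z\otimes Z')$, written $\varphi\cdot\psi$, such that
\begin{equation}\label{eqLax}
\Gamma(c_{Z,Z'})(\varphi\cdot\psi)=\psi\cdot\varphi .
\end{equation}
Since $\cB$ is semisimple, $\Gamma$ is exact. We fix $\Gamma$ and extend it to graded objects componentwise.

Let $A$ be a graded Hopf algebra. The braided tensor power $A^{\otimes p}$ is an algebra in $\cB$, so $\Gamma(A^{\otimes p})$ is an ordinary algebra. For $f\in\Gamma(A^{\otimes p})$, $g\in\Gamma(A^{\otimes q})$ and $1\leq i\leq p$, put
\begin{equation}\label{eqComp}
f\circ_ig=\Delta_i^{(q)}(f)\,\bigl(1^{\otimes (i-1)}\otimes g\otimes1^{\otimes(p-i)}\bigr)\in\Gamma(A^{\otimes(p+q-1)}),
\end{equation}
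where $\Delta_i^{(q)}$ applies the iterated coproduct $A\to A^{\otimes q}$ to the $i$-th factor.

\begin{lemma}
The operations \eqref{eqComp} satisfy the axioms of a non-symmetric operad, and the element $e=1\otimes1$ satisfies $e\circ_1e=e\circ_2e$.
\end{lemma}
\begin{proof}
The axiom for nested insertions holds because the maps $\Delta_i^{(q)}$ are algebra morphisms and $\Delta$ is coassociative. For insertions at two different places we need in addition that elements $g$, $h$ placed on disjoint blocks of factors commute. In the braided tensor product we have $(g\otimes1)(1\otimes h)=g\cdot h$ and $(1\otimes h)(g\otimes1)=\Gamma(c)(h\cdot g)$. These are equal by \eqref{eqLax}. The last assertion is clear.
\end{proof}

As in \cite[App.\,A]{FGSW}, we obtain a Gerstenhaber bracket and a differential $d=[e,-]$. The normalized cochains are stable under both. They form a dg Lie algebra
\[ \fg(A)=\bigoplus_{j\geq0}\fg^j(A),\qquad \fg^j(A)=\Gamma\bigl(\bar A^{\otimes(j+1)}\bigr). \]
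Up to signs, its underlying complex is $\Gamma(\Omega(A))[1]$. In particular $\mathrm{H}^0(\fg(A))=\Gamma(P(A))$, and the bracket on $\fg^0(A)$ is the commutator.

We call a dg Lie algebra {\em positive} if it lies in degrees $\geq0$ and has an additional grading by lengths $n\geq1$, preserved by $d$ and additive under the bracket. Its Maurer--Cartan elements and gauge transformations are taken in the completion with respect to the length, denoted by a hat. The algebra $\fg(A)$ is positive. An element $x\in\widehat\fg^{\,1}(A)$ is a Maurer--Cartan element if and only if $J=1+x$ is a {\em twist}:
\begin{equation}\label{eqTwist}
(\Delta\otimes\id)(J)\,(J\otimes1)=(\id\otimes\Delta)(J)\,(1\otimes J).
\end{equation}
An element $u\in1+\widehat\fg^{\,0}(A)$ acts by $J\mapsto\Delta(u)\,J\,(u^{-1}\otimes u^{-1})$.

\subsection{Homotopy abelian dg Lie algebras}\label{subLinf}

We use the following standard facts, for which see \cite{Man}.

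\smallskip\noindent
{\bf (L1)} A contraction of a dg Lie algebra $\fg$ onto its cohomology $\mathcal H$ gives a {\em minimal model}. This is an $L_\infty$ structure $(\ell_k)_{k\geq2}$ on $\mathcal H$, with $\ell_k$ graded antisymmetric of degree $2-k$ and $\ell_2$ the induced bracket, together with an $L_\infty$ quasi-isomorphism $(f_k)_{k\geq 1}:\mathcal H\to\fg$. Both are given by sums over trees. They are therefore homogeneous and equivariant whenever the contraction is. The algebra $\fg$ is homotopy abelian if and only if all $\ell_k$ vanish.

\smallskip\noindent
{\bf (L2)} Two minimal models are related by an $L_\infty$ isomorphism whose linear term is the identity. Hence, if $\ell_j=0$ for all $j<k$ in one of them, the same holds in the other, and the two operations $\ell_k$ agree.

\smallskip\noindent
{\bf (L3)} A length-preserving $L_\infty$ quasi-isomorphism between positive algebras induces a bijection on gauge classes of Maurer--Cartan elements. This is the filtered Goldman--Millson theorem \cite{GoMi,DR}. By the spectral sequence of the length filtration, it remains a quasi-isomorphism of the completions after twisting by a Maurer--Cartan element.

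\begin{proposition}\label{propMC}
Let $\fg$ be positive and homotopy abelian, with a homogeneous minimal model. For $y=\sum_ny_n\in\widehat{\mathcal H}^1$ put
\[ x(y)=\sum_{k\geq1}\frac1{k!}f_k(y,\ldots,y). \]
\begin{enumerate}
\item The elements $x(y)$ represent each gauge class of Maurer--Cartan elements exactly once.
\item The length $n$ component of $x(y)$ is the sum of the cocycle $f_1(y_n)$, which represents $y_n$, and of a polynomial in $y_1,\ldots,y_{n-1}$.
\item The dg Lie algebra $(\widehat\fg,\,d+[x(y),-])$ is homotopy abelian, with cohomology $\widehat{\mathcal H}$.
\end{enumerate}
\end{proposition}
\begin{proof}
All operations on $\mathcal H$ vanish. So every $y$ is a Maurer--Cartan element, the gauge action is trivial, and twisting by $y$ changes nothing. Items 1 and 3 now follow from (L3). Item 2 holds because the $f_k$ preserve the length and all lengths are positive.
\end{proof}

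\section{The weight filtration of the shuffle algebra}\label{secWeight}

Our aim here is the following theorem, which is the only place where geometry and unitarity are used. Tensor products of filtered objects carry the tensor product filtration.

\begin{theorem}\label{thmFilt}
For every $V\in\cB$, the Hopf algebra $S=S(V)$ has a filtration $F_0\subset F_1\subset\cdots$ by graded subobjects, finite and exhaustive in each length, with the following properties.
\begin{enumerate}
\item The product and coproduct preserve the filtration, and $F_0=\Nich(V)$.
\item The Hopf algebra $\gr S$ is the Nichols algebra of its primitive part.
\item In each length $n\geq2$, the inclusion $F_0\Omega(S)\to F_1\Omega(S)$ induces zero on cohomology.
\end{enumerate}
\end{theorem}

\subsection{Hopf algebras from perverse sheaves}

Let $X_n=\Sym^n(\CC)$ be the space of effective divisors of degree $n$ on $\CC$, stratified by multiplicities. Denote by $j:X_n^\circ\to X_n$ the open stratum. It is the complement of the discriminant hypersurface, and its fundamental group is the braid group. Let $D\subset X_n$ be the line of divisors $n[t]$, and let $i$ be the inclusion of the point $n[0]$.

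Let $\mathcal P_n$ be the category of perverse sheaves on $X_n$ with values in $\cB$, constructible for this stratification. As $\cB$ is semisimple, such a sheaf is a collection of ordinary perverse sheaves, its isotypic components, indexed by the simple objects of $\cB$.

Let $\iota:\Sym^n(\RR)\to X_n$ be the inclusion of the divisors supported on the real line. For a composition $\alpha=(\alpha_1,\ldots,\alpha_q)$ of $n$, the divisors $\sum_s\alpha_s[t_s]$ with $t_1<\cdots<t_q$ form a cell of dimension $q$ in $\Sym^n(\RR)$. For $\cF\in\mathcal P_n$, let $E_\alpha(\cF)$ be the stalk of $\iota^!\cF$ on this cell.

Given $V\in\cB$, let $\cL_n$ be the local system on $X_n^\circ$ with fibre $V^{\otimes n}$. The braid group acts through the braiding, twisted by the sign character, which is the Koszul sign of the shift below. Put
\[ \cS_n=Rj_*\cL_n[n]\in\mathcal P_n . \]
We need the following part of the results of Kapranov and Schechtman.

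\begin{theorem}[{\cite[\S3.3 and \S\S4--5]{KS}}]\label{thmKS}
\leavevmode
\begin{enumerate}
\item For $\cF\in\mathcal P_n$ the complex $\iota^!\cF$ is a sheaf in degree $0$, constant on the cells. In particular the functors $E_\alpha:\mathcal P_n\to\cB$ are exact.
\item For $a+b=n$ with $a,b\geq1$ there are natural transformations of functors on $\mathcal P_n$
\[ \Delta:E_{(n)}\to E_{(a,b)},\qquad\mu:E_{(a,b)}\to E_{(n)} . \]
The first is the generalization map of the sheaf $\iota^!\cF$. The second comes from the last differential of the Cousin resolution, and the cokernel of $\mu:\bigoplus_{a,b}E_{(a,b)}(\cF)\to E_{(n)}(\cF)$ is $\mathrm{H}^{-1}(i^*\cF)$.
\item Let $(\cF_n)$ be a factorizable system and $A_n=E_{(n)}(\cF_n)$. Factorization and the K\"unneth formula identify $E_\alpha(\cF_n)$ with $A_{\alpha_1}\otimes\cdots\otimes A_{\alpha_q}$. The maps $\Delta$ and $\mu$ then make $A$ a graded Hopf algebra.
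\item The system $(\cS_n)$ gives $S(V)$, and its subsystem $(j_{!*}\cL_n[n])$ gives $\Nich(V)$.
\end{enumerate}
\end{theorem}

Rescaling the points of a divisor preserves all strata and cells, and contracts $X_n$ to $n[0]$. The contraction principle therefore gives natural isomorphisms
\begin{equation}\label{eqContr}
R\Gamma_c(X_n,\cF)\cong i^!\cF\cong R\Gamma_c\bigl(\Sym^n(\RR),\iota^!\cF\bigr).
\end{equation}
The right-hand side is computed by the cellular complex
\begin{equation}\label{eqCell}
\Omega(\cF):\qquad E_{(n)}(\cF)\longrightarrow\bigoplus_{a+b=n}E_{(a,b)}(\cF)\longrightarrow\cdots\longrightarrow E_{(1,\ldots,1)}(\cF),
\end{equation}
placed in degrees $1,\ldots,n$. Its differential is the alternating sum of the generalization maps. For $\cF=\cS_n$ it is the length $n$ part of the cobar complex $\Omega(S(V))$.

\subsection{Weights}

The isotypic components of $\cL_n$ are unitary local systems. Their monodromies at infinity have finite order. Indeed, on the Fulton--MacPherson compactification of the ordered configuration space, the monodromy around a boundary divisor is conjugate to a product of commuting powers of full twists. These have finite order by Vafa's theorem \cite[\S8.18]{EGNO}.

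The underlying real local systems are thus polarizable variations of Hodge structure of type $(0,0)$, and Saito's theory with real coefficients applies \cite{Sai1,Sai2}. (For Yetter--Drinfeld modules over a finite group the monodromy is finite and rational coefficients suffice.) So $\cL_n[n]$ is pure of weight $n$, and $\cS_n$ underlies a mixed Hodge module of weights $\geq n$. We write
\[ W_r\cS_n\subset\cS_n \]
for the part of weights $\leq n+r$. Every morphism between unitary local systems is a morphism of these variations. This applies in particular to multiplication by $\sqrt{-1}$. Hence $W_r\cS_n$ is an object of $\mathcal P_n$. We use four properties.

\smallskip\noindent
{\bf (W1)} The filtration is finite, and $W_0\cS_n=j_{!*}\cL_n[n]$.

\smallskip\noindent
{\bf (W2)} Each $\gr^W_r\cS_n$ is pure, so it decomposes by strict support. Thus it is a direct sum $\cF'\oplus\cF''$, where $\cF''$ is supported on $D$ and $\cF'$ has no non-zero subobject or quotient supported on $D$.

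\smallskip\noindent
{\bf (W3)} If a mixed Hodge module $\cF$ has weights $\leq w$, then $\mathrm{H}^q_c(X_n,\cF)$ has weights $\leq w+q$. If it has weights $\geq w$, then $\mathrm{H}^q(i^!\cF)$ has weights $\geq w+q$ \cite[\S4.5]{Sai2}.

\smallskip\noindent
{\bf (W4)} Let $U_1,\ldots,U_q$ be small disjoint discs centered on the real line. On $U=\prod_s\Sym^{\alpha_s}(U_s)$, the factorization isomorphism $\cS_n\cong\cS_{\alpha_1}\boxtimes\cdots\boxtimes\cS_{\alpha_q}$ identifies $W$ with the tensor product of the filtrations $W$.

\smallskip

Let us justify (W4), since $U$ is only open in the analytic topology. The external product is the direct image of the unitary local system $\cL_{\alpha_1}\boxtimes\cdots\boxtimes\cL_{\alpha_q}$ from the complement of a hypersurface. Its weight filtration is the tensor product filtration. Now the weight filtration of such a direct image across a hypersurface $\{f=0\}$ is induced by the monodromy filtration of the unipotent nearby cycles for $f$, see \cite[\S2]{Sai2} and \cite[\S\S4--5]{BB}. This description is topological and local. It does not change when $f$ is multiplied by an invertible function. On $U$ the two local systems are isomorphic, and the discriminant of degree $n$ is the product of the discriminants of degrees $\alpha_s$ and of an invertible function. So the two filtrations agree.

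\subsection{Proof of Theorem \ref{thmFilt}}

Define $F_rS_n=E_{(n)}(W_r\cS_n)$. By exactness of $E_{(n)}$ this is a finite exhaustive filtration of $S_n$. By (W4) and the K\"unneth formula,
\begin{equation}\label{eqFact}
E_\alpha(W_r\cS_n)=F_r\bigl(S_{\alpha_1}\otimes\cdots\otimes S_{\alpha_q}\bigr)
\end{equation}
for every composition $\alpha$.

\smallskip

1. Apply the naturality of $\Delta$ and $\mu$ to the inclusion $W_r\cS_n\subset\cS_n$. Together with \eqref{eqFact}, it shows that the coproduct and the product of $S$ preserve the filtration. We have $F_0=\Nich(V)$ by (W1) and Thm.\,\ref{thmKS}(4).

\smallskip

2. Put $A=\gr S$ and $\cF=\gr^W_r\cS_n$. By \eqref{eqFact} and exactness, the level $r$ parts of $A_n$ and of $A_a\otimes A_b$ are $E_{(n)}(\cF)$ and $E_{(a,b)}(\cF)$. The structure maps between them are $\Delta$ and $\mu$. Write $\cF=\cF'\oplus\cF''$ as in (W2). The maps $\Delta$ and $\mu$ respect this decomposition.

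As $\cF''$ is supported on $D$, we have $E_{(a,b)}(\cF'')=0$. For $\cF'$, the strict support and cosupport conditions along the one-dimensional stratum $D$ give
\[ \mathrm{H}^{1}(i^!\cF')=0,\qquad\mathrm{H}^{-1}(i^*\cF')=0 . \]
By \eqref{eqCell}, the first equality says that the reduced coproduct is injective on $E_{(n)}(\cF')$. By Thm.\,\ref{thmKS}(2), the second says that the product maps onto $E_{(n)}(\cF')$. Therefore, in length $n$ and level $r$, the primitive part of $A$ is $E_{(n)}(\cF'')$ and the decomposable part is $E_{(n)}(\cF')$. Hence $\bar A=P(A)\oplus\bar A^2$, and Lemma \ref{lemRec} applies.

\smallskip

3. By \eqref{eqCell} and \eqref{eqFact}, the length $n$ part of $F_r\Omega(S)$ is $\Omega(W_r\cS_n)$. We must therefore show that the morphism of mixed Hodge structures
\begin{equation}\label{eqZero}
\mathrm{H}^q(i^!W_0\cS_n)\longrightarrow\mathrm{H}^q(i^!W_1\cS_n)
\end{equation}
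is zero. By \eqref{eqContr} its source is $\mathrm{H}^q_c(X_n,W_0\cS_n)$, which has weights $\leq n+q$ by (W3).

Since $n\geq2$, the point $n[0]$ lies outside $X_n^\circ$, so $i^!\cS_n=0$. The target of \eqref{eqZero} is then isomorphic to $\mathrm{H}^{q-1}\bigl(i^!(\cS_n/W_1\cS_n)\bigr)$. The quotient $\cS_n/W_1\cS_n$ has weights $\geq n+2$. By (W3), the target has weights $\geq n+q+1$. So \eqref{eqZero} is zero. \qed

\section{Vanishing of the obstructions}\label{secCore}

We now prove the central result. The induction changes the object $V$ at each step, so it has to be carried out for all objects at once.

\begin{theorem}\label{thmCore}
For every $V\in\cB$ and every coefficient functor $\Gamma$, the dg Lie algebra $\fg(\Nich(V))$ is homotopy abelian.
\end{theorem}

We first translate Thm.\,\ref{thmFilt}. Fix $V$, and put $S=S(V)$ and $A=\gr S$. The dg Lie algebra $\fg(S)$ is filtered. Since $\Gamma$ is exact, its associated graded is $\fg(A)$, and the level $0$ part of $\fg(A)$ is $\fg(\Nich(V))$. Let
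\[ \mathcal H=\bigoplus_{r\geq0}\mathcal H_{[r]} \]
be the cohomology of $\fg(A)$, graded by the level. Choose a contraction of $\fg(A)$ onto $\mathcal H$ which is homogeneous for the length and the level, and let $(\ell_k)$ be the resulting minimal model. Its restriction to $\mathcal H_{[0]}$ is a minimal model of $\fg(\Nich(V))$. Let $\partial:\mathcal H_{[r]}\to\mathcal H_{[r-1]}$ be the first differential of the spectral sequence of the filtration. It has degree $1$ and vanishes on $\mathcal H_{[0]}$.

\begin{lemma}\label{lemTrade}
\leavevmode
\begin{enumerate}
\item Every class in $\mathcal H_{[0]}$ of degree $\geq1$ lies in $\partial(\mathcal H_{[1]})$.
\item Let $k\geq2$ and assume that $\ell_j=0$ on $\mathcal H$ for $2\leq j<k$. Then for homogeneous classes
\[ \partial\,\ell_k(a_1,\ldots,a_k)=\sum_{s=1}^k\pm\,\ell_k(a_1,\ldots,\partial a_s,\ldots,a_k). \]
\end{enumerate}
\end{lemma}
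\begin{proof}
1. Such a class is a sum of classes of lengths $\geq2$. By Thm.\,\ref{thmFilt}(3) and exactness of $\Gamma$, it becomes zero in the cohomology of $F_1\fg(S)$. It is thus in the image of the connecting homomorphism of $0\to F_0\fg(S)\to F_1\fg(S)\to\gr_1\fg(S)\to0$, which is $\partial$.

2. Split the filtration in each degree and length, so as to identify the vector spaces $\fg(S)$ and $\fg(A)$. The differential and the bracket of $\fg(S)$ are then those of $\fg(A)$ plus terms which lower the level.

Apply homotopy transfer along the chosen contraction, treating the extra terms of the differential as part of the perturbation. The sums over trees are finite, because each such term lowers the level. We obtain an $L_\infty$ structure
\[ \lambda_j=\lambda_j^{(0)}+\lambda_j^{(1)}+\cdots\qquad(j\geq1) \]
on $\mathcal H$, where $\lambda_j^{(t)}$ lowers the total level by $t$. By construction $\lambda_1^{(0)}=0$, $\lambda_1^{(1)}=\partial$ and $\lambda_j^{(0)}=\ell_j$ for $j\geq2$. The part of the $L_\infty$ relation with $k$ inputs which lowers the level by $1$ reads
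\[ \sum_{p+q=k+1}\Bigl(\pm\,\lambda_p^{(0)}\circ\lambda_q^{(1)}\pm\lambda_p^{(1)}\circ\lambda_q^{(0)}\Bigr)=0, \]
where $\circ$ denotes the signed sum over all insertions. As $\lambda_j^{(0)}=0$ for $j<k$, only the terms $\ell_k\circ\partial$ and $\partial\circ\ell_k$ remain.
\end{proof}

\begin{proof}[Proof of Thm.\,\ref{thmCore}]
Fix $\Gamma$. We show by induction on $k\geq2$ that $\ell_k=0$ in a minimal model of $\fg(\Nich(V))$, for all $V\in\cB$. Assume this for all smaller $k$. By (L2), $\ell_k$ is then independent of the minimal model. We prove by a second induction, on $N\geq0$, the following statement:
\begin{quote}
$(*_N)$ For all $V\in\cB$, we have $\ell_k(a_1,\ldots,a_k)=0$ whenever the degrees of the classes $a_s$ add up to $N$.
\end{quote}

Let $N=0$. If $k\geq3$, the result has degree $2-k<0$, so it vanishes. If $k=2$, then $a_1,a_2\in\Gamma(V)$. Their bracket lies in $\mathrm{H}^0(\fg(\Nich(V)))=\Gamma(V)$ and has length $2$, so it vanishes too.

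Let $N\geq1$, fix $V$, and use the notation introduced before Lemma \ref{lemTrade}. We claim that both induction hypotheses hold for $\fg(A)$. By Thm.\,\ref{thmFilt}(2) we have $A=\Nich(P)$ with $P=\bigoplus_nP_n$. In lengths $\leq n$ this algebra coincides with $\Nich(V')$, where $V'=P_1\oplus\cdots\oplus P_n$ is an object of $\cB$ and $\Nich(V')$ carries the length induced from $P$. An operation whose output has length $\leq n$ involves only the bracket and the contraction in lengths $\leq n$. It is thus also an operation in a minimal model of $\fg(\Nich(V'))$. This proves the claim: on $\mathcal H$ we have $\ell_j=0$ for $2\leq j<k$, and $\ell_k$ vanishes on classes of total degree $N-1$.

Now let $a_1,\ldots,a_k\in\mathcal H_{[0]}$ have total degree $N$. By antisymmetry we may assume that $a_1$ has degree $\geq1$. By Lemma \ref{lemTrade}(1) we have $a_1=\partial b$, where the degree of $b\in\mathcal H_{[1]}$ is smaller by one. Since $\partial a_s=0$ for all $s$, Lemma \ref{lemTrade}(2) gives
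\[ \ell_k(a_1,a_2,\ldots,a_k)=\pm\,\partial\,\ell_k(b,a_2,\ldots,a_k). \]
The classes $b,a_2,\ldots,a_k$ have total degree $N-1$, so the right-hand side is zero. This proves $(*_N)$ and the theorem.
\end{proof}

\section{Module categories}\label{secMod}

In this section we deduce Thm.\,\ref{introMod}. Let $\cC_0$ be a unitary fusion category. Its center $\cB=\mathcal Z(\cC_0)$ is a unitary braided fusion category \cite{Gal}. We write $t^Z_Y:Z\otimes Y\to Y\otimes Z$ for the half-braiding of $Z\in\cB$, so that $c_{Z,Z'}=t^Z_{Z'}$.

Let $B=\Nich(V)$ be a finite Nichols algebra in $\cB$, and let $\cC$ be the category of left $B$-modules in $\cC_0$. The tensor product of two modules is defined by means of $\Delta$ and $t^B$. We denote by $U:\cC\to\cC_0$ the forgetful functor and regard $\cC_0\subset\cC$ as the trivial modules. As $\bar B$ is nilpotent, $\cC_0$ contains all simple objects of $\cC$.

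Let $\cM_0$ be a finite $\cC_0$-module category, which we may assume to be strict. Let $\cM$ be its inflation, so that $X\rhd M=U(X)\rhd M$ and the mixed associator is the identity. Then $\Cmix^n(\cM)$ is the algebra of natural endomorphisms of $X_1\otimes\cdots\otimes X_n\rhd M$, with $X_s\in\cC$. The spaces $\Cmix^n(\cM)$ form a cosimplicial algebra, and $\Cmix^\bullet(\cM)[1]$ is a dg Lie algebra \cite[\S2.1, App.\,A]{FGSW}.

\subsection{Reduction to twists}

For $Z\in\cB$, let $K^p(Z)$ be the space of natural transformations
\[ Y_1\otimes\cdots\otimes Y_p\rhd M\longrightarrow Z\otimes Y_1\otimes\cdots\otimes Y_p\rhd M\qquad(Y_s\in\cC_0,\ M\in\cM_0). \]
The half-braiding of $Z$ identifies $K^\bullet(Z)$ with the cosimplicial space $\Cmix^\bullet(\cM_0;\mathsf{Id},Z\rhd-)$. The generalized Ocneanu rigidity theorem \cite[Thm.\,5]{FGSW} states that, over a fusion category of non-zero dimension, the mixed associator cohomology with right exact coefficients vanishes in positive degrees. So the cohomology of $K^\bullet(Z)$ is concentrated in degree $0$, where it equals
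\[ \Gamma(Z)=\bigl\{\varphi_M:M\to Z\rhd M\text{ natural}\ \big|\ (t^Z_Y\rhd\id_M)\,\varphi_{Y\rhd M}=\id_Y\rhd\varphi_M\text{ for all }Y\in\cC_0\bigr\}. \]
For $\varphi\in\Gamma(Z)$ and $\psi\in\Gamma(Z')$, put
\[ (\varphi\cdot\psi)_M=(\id_Z\rhd\psi_M)\,\varphi_M=\varphi_{Z'\rhd M}\,\psi_M . \]
The condition defining $\Gamma(Z)$, applied with $Y=Z'$, gives \eqref{eqLax}. Hence $\Gamma$ is a coefficient functor.

\begin{proposition}\label{propRed}
There is a grading of the cosimplicial algebra $\Cmix^\bullet(\cM)$ by length, whose positive part consists of the cochains vanishing on $\cC_0$. There is a length-preserving morphism of cosimplicial algebras $\Gamma(B^{\otimes\bullet})\to\Cmix^\bullet(\cM)$ which is a quasi-isomorphism.
\end{proposition}
\begin{proof}
For $X_1,\ldots,X_n\in\cC$, the braided tensor product algebra $B^{\otimes n}$ acts on $X_1\otimes\cdots\otimes X_n$: the $s$-th factor is moved past $X_1,\ldots,X_{s-1}$ by the half-braiding and then acts on $X_s$. Composing with this action defines a map
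\begin{equation}\label{eqDiag}
K^n(B^{\otimes n})\longrightarrow\Cmix^n(\cM).
\end{equation}
It is bijective, by the adjunction between $U$ and the free module functor in each variable. Its inverse evaluates a cochain on the free modules $B\otimes Y_s$, precomposes with the units, and moves the copies of $B$ to the left. The length on $B^{\otimes n}$ gives the required grading.

The spaces $K^p(B^{\otimes q})$ form a bicosimplicial vector space. In the second direction the outer cofaces insert units, the inner cofaces apply $\Delta$, and the codegeneracies apply the counit. The map \eqref{eqDiag} identifies its diagonal with $\Cmix^\bullet(\cM)$. Indeed, $B$ acts on $X_s\otimes X_{s+1}$ through $\Delta$, which accounts for the inner cofaces. For the two outer cofaces the new object is not acted upon, which corresponds to inserting a unit. For $\partial_0$, the inverse half-braiding occurring in $K^\bullet$ cancels the half-braiding occurring in the action. Finally $B$ acts on $\one$ through the counit.

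For each $q$ the augmentation $\Gamma(B^{\otimes q})\to K^\bullet(B^{\otimes q})$ is a quasi-isomorphism. By the Eilenberg--Zilber theorem, so is the induced map from $\Gamma(B^{\otimes\bullet})$ to the diagonal. It sends $\varphi$ to $\varphi_{X_1\otimes\cdots\otimes X_n\rhd M}$ followed by the action. This map is multiplicative, by naturality of $\varphi$ and associativity of the action.
\end{proof}

On both sides the operations $\circ_i$ are products of iterated cofaces, so they are preserved. Let $\mathfrak n\subset\Cmix^\bullet(\cM)[1]$ be the dg Lie subalgebra of normalized cochains, which has the same cohomology. Let $\mathfrak r\subset\mathfrak n$ be its part of positive length. We obtain quasi-isomorphisms of dg Lie algebras
\begin{equation}\label{eqQis}
\fg(B)\longrightarrow\mathfrak r,\qquad\Gamma(\one)[1]\oplus\fg(B)\longrightarrow\mathfrak n .
\end{equation}
The summand $\Gamma(\one)[1]$ is central, because bracketing with a $0$-cochain inserts the object $\one$, on which normalized cochains vanish. In particular $\Hmix^2(\cM)=\mathrm{H}^1(\fg(B))$.

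\subsection{Deformations and classification}

Since $B$ is finite, only finitely many lengths occur in each degree, so no completion is needed. By Thm.\,\ref{thmCore} we can apply Prop.\,\ref{propMC} to $\fg(B)$. For $y\in\Hmix^2(\cM)$ let $m^y$ be the image of the twist $1+x(y)$ in $\Cmix^2(\cM)$. It depends polynomially on $y$, and its linear term represents $y$.

\begin{theorem}\label{thmMix}
\leavevmode
\begin{enumerate}
\item Each $m^y$ is a mixed associator which restricts to the identity on $\cC_0$. Every mixed associator with this property is equivalent to exactly one $m^y$ by a module functor $(\mathrm{Id}_\cM,\gamma)$ with $\gamma$ the identity on $\cC_0$.
\item For every $y$, the dg Lie algebra $\Cmix^\bullet(\cM,m^y)[1]$ is homotopy abelian, and $\Hmix^n(\cM,m^y)\cong\Hmix^n(\cM)$ for all $n$.
\item Every deformation of $m^y$ over $\CC[h]/\langle h^{N+1}\rangle$ lifts to all orders.
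\end{enumerate}
\end{theorem}
\begin{proof}
1. A normalized cochain which restricts to the identity on $\cC_0$ has the form $\id+x$ with $x\in\mathfrak r^1$. It is invertible because $x$ is nilpotent. It is a mixed associator if and only if $x$ is a Maurer--Cartan element. Likewise, the isomorphisms $\gamma$ in the statement form the gauge group $\id+\mathfrak r^0$. The claim follows from (L3), applied to the first map in \eqref{eqQis}, and from Prop.\,\ref{propMC}(1).

2. The bracket on cochains does not involve the mixed associator, and the differential of $(\cM,m^y)$ is the bracket with $m^y$ \cite[App.\,A]{FGSW}. So the normalized complex of $(\cM,m^y)$ is $\mathfrak n$ twisted by $x(y)$. The second map in \eqref{eqQis} remains a quasi-isomorphism after this twist, since the length filtration is finite in each degree. Now apply Prop.\,\ref{propMC}(3).

3. These deformations are the Maurer--Cartan elements of the normalized complex with coefficients in the ideal $\langle h\rangle$. The Maurer--Cartan functor of a homotopy abelian dg Lie algebra is smooth \cite{Man}.
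\end{proof}

Assume now that $\cM_0$ is semisimple and indecomposable. The group $\Aut_{\cC_0}(\cM_0)$ of isomorphism classes of module autoequivalences is finite. It acts on the coefficient functor $\Gamma$, hence on $\fg(B)$ and linearly on $\Hmix^2(\cM)$. We choose the contraction to be equivariant, so that $y\mapsto m^y$ is equivariant.

\begin{theorem}\label{thmClass}
Every indecomposable finite semisimple $\cC$-module category is equivalent to some $(\cM,m^y)$. The $\cC_0$-module category $\cM_0$ is unique up to equivalence, and $y$ is unique up to the action of $\Aut_{\cC_0}(\cM_0)$.
\end{theorem}
\begin{proof}
Let $\mathcal N$ be such a module category and let $\cM_0$ be its restriction to $\cC_0$. For simple objects $M,M'$, consider the two functors
\[ X\mapsto\Hom(M',X\rhd M),\qquad X\mapsto\Hom(M',U(X)\rhd M) \]
from $\cC$ to vector spaces. They are exact and they agree on simple objects. An exact functor is represented by a projective object, which is determined by the values on simple objects. So the two functors are isomorphic.

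We thus get a natural isomorphism $\eta_{X,M}:X\rhd M\to U(X)\rhd M$. After composing it with $\eta^{-1}_{U(X),M}$, we may assume that it is the identity on $\cC_0$. In particular $\cM_0$ is indecomposable. Transporting the mixed associator of $\mathcal N$ along $\eta$ gives a mixed associator on the inflation $\cM$ which extends that of $\cM_0$. By Thm.\,\ref{thmMix}(1), $\mathcal N$ is equivalent to some $(\cM,m^y)$.

The category $\cM_0$ is determined by restriction. An equivalence $(\cM,m^y)\to(\cM,m^{y'})$ restricts to an element $\Theta\in\Aut_{\cC_0}(\cM_0)$. By equivariance, $\Theta$ itself is an equivalence from $(\cM,m^y)$ to $(\cM,m^{\Theta y})$. So there is an equivalence from $(\cM,m^{\Theta y})$ to $(\cM,m^{y'})$ whose restriction to $\cC_0$ is isomorphic to the identity. We may replace it by an isomorphic one of the form $(\mathrm{Id}_\cM,\gamma)$ with $\gamma$ the identity on $\cC_0$. Then Thm.\,\ref{thmMix}(1) gives $y'=\Theta y$.
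\end{proof}

There are finitely many possibilities for $\cM_0$, by Ocneanu rigidity \cite[\S9.1]{EGNO}. This completes the proof of Thm.\,\ref{introMod}.

\section{Pointed Hopf algebras}\label{secHopf}

Let $G$ be a finite group and let $V=\bigoplus_{g}V_g$ be a finite-dimensional Yetter--Drinfeld module over $G$. Put $B=\Nich(V)=T(V)/I$ and $H=B\#\CC G$. We allow $B$ to be infinite-dimensional. Recall that $R=I/(VI+IV)$. The length $n$ part of $\mathrm{H}^2(B,\CC)$ is identified with $R_n^*$ by sending a normalized Hochschild cocycle $f$ to the linear form
\begin{equation}\label{eqRel}
\sum_sa_sx_s\longmapsto\sum_sf(\bar a_s,x_s)\qquad\bigl(a_s\in T(V)_{n-1},\ x_s\in V\bigr),
\end{equation}
where $\bar a_s$ is the image of $a_s$ in $B$.

\subsection{Hopf cocycles}

A {\em Hopf 2-cocycle} on $H$ is a normalized, convolution invertible form $\sigma:H\otimes H\to\CC$ such that
\[ \sigma(a_{(1)},b_{(1)})\,\sigma(a_{(2)}b_{(2)},c)=\sigma(b_{(1)},c_{(1)})\,\sigma(a,b_{(2)}c_{(2)}). \]
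The {\em cocycle deformation} $H^\sigma$ is the coalgebra $H$ with the product
\begin{equation}\label{eqProd}
a\cdot_\sigma b=\sigma(a_{(1)},b_{(1)})\,a_{(2)}b_{(2)}\,\sigma^{-1}(a_{(3)},b_{(3)}).
\end{equation}
We call $\sigma$ {\em balanced} if its restriction to $B\otimes B$ is $G$-invariant and $\sigma(ag,bh)=\sigma(a,g\cdot b)$ for all $a,b\in B$ and $g,h\in G$.

\begin{theorem}\label{thmCoc}
For every $\lambda=(\lambda_n)\in\prod_n\Hom_G(R_n,\CC)$ there is a balanced Hopf 2-cocycle $\sigma_\lambda$ on $H$ with the following property. For $n\geq1$, its length $n$ component on $B\otimes B$ is the sum of a Hochschild cocycle, linear in $\lambda_n$ and representing it, and of a polynomial in the $\lambda_s$ with $s<n$. Every balanced Hopf 2-cocycle is equivalent to exactly one $\sigma_\lambda$ under the gauge action of the $G$-invariant unital linear forms on $B$.
\end{theorem}
\begin{proof}
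Let $\cB$ be the opposite of the category of Yetter--Drinfeld modules over $G$. It is a unitary braided fusion category. We regard $B$ as a Hopf algebra in $\cB$, with product and coproduct exchanged. It is again the Nichols algebra of $V$, because the condition in Lemma \ref{lemRec} is self-dual. The functor $\Gamma(Z)=\Hom_G(Z,\CC)$ is a coefficient functor.

With these choices $\Gamma(B^{\otimes n})$ consists of the $G$-invariant forms on $B^{\otimes n}$, with the braided convolution product. The complex $\fg(B)$ is the $G$-invariant part of the normalized Hochschild complex of $B$ with trivial coefficients. So its completed first cohomology is $\prod_n\Hom_G(R_n,\CC)$.

Extend a $G$-invariant form $f$ from $B^{\otimes n}$ to $H^{\otimes n}$ by
\[ f(a_1g_1,\ldots,a_ng_n)=f(a_1,\,g_1\cdot a_2,\,\ldots,\,g_1\cdots g_{n-1}\cdot a_n). \]
By the formulas for the product and coproduct of a bosonization, this extension preserves cofaces and convolution products. Hence \eqref{eqTwist} holds for $J$ if and only if the extension of $J^{-1}$ is a Hopf 2-cocycle. By Thm.\,\ref{thmCore} and Prop.\,\ref{propMC}, we can take for $\sigma_\lambda$ the extension of $(1+x(-\lambda))^{-1}$.
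\end{proof}

\begin{corollary}\label{corBetti}
Assume that $H$ is finite-dimensional, and let $\sigma$ be a Hopf 2-cocycle which is trivial on $G\times G$. Then $\dim\mathrm{H}^n(H^\sigma,\CC)=\dim\mathrm{H}^n(H,\CC)$ for all $n$, and the Gerstenhaber bracket on $\mathrm{H}^\bullet(H^\sigma,\CC)$ vanishes.
\end{corollary}
\begin{proof}
The dual $H^*$ is the bosonization of a Nichols algebra by the algebra of functions on $G$. So $\cC=H^*\text{-}\mathrm{mod}$ is as in \S\ref{secMod}, with $\cC_0$ the category of $G$-graded vector spaces. Take $\cM=\mathrm{vect}_\CC$. The cocycle $\sigma$ defines a mixed associator on $\cM$ which is the identity on $\cC_0$. Its deformation complex is the Cartier complex of $(H^\sigma)^*$ \cite[\S4.2]{FGSW}, that is, the Hochschild complex of $H^\sigma$ with trivial coefficients. Apply Thm.\,\ref{thmMix}.
\end{proof}

\subsection{Liftings}

A {\em lifting} of $H$ is a pointed Hopf algebra $H'$ whose associated graded Hopf algebra for the coradical filtration is $H$. The following induction on the relations is adapted from the strategy of \cite{AAGMV}. Thm.\,\ref{thmCoc} supplies the existence statement that it needs at each step.

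\begin{theorem}\label{thmLift}
If every morphism of Yetter--Drinfeld modules $R\to V$ is zero, then every lifting of $H$ is isomorphic to some $H^{\sigma_\lambda}$.
\end{theorem}
\begin{proof}
Let $\cT=T(V)\#\CC G$, and let $\cT_{\leq n}$ be its part of length at most $n$. For a lifting $H'$, let $P_g$ be the space of elements $a$ with $\Delta(a)=a\otimes1+g\otimes a$. Then $P_g/\CC(1-g)=V_g$. Choose a $G$-equivariant splitting of $\bigoplus_gP_g\to V$. It defines a surjective Hopf algebra morphism $\pi':\cT\to H'$, and $P_g=\CC(1-g)\oplus\pi'(V_g)$.

For a balanced cocycle $\sigma$, the identity maps of $V$ and $G$ define in the same way a morphism $\pi_\sigma:\cT\to H^\sigma$. Both morphisms are filtered, and the associated graded map is the projection $\cT\to H$. So the leading terms of the elements of either kernel form $I\#\CC G$.

We choose $\lambda_2,\lambda_3,\ldots$ successively so that, for $\sigma=\sigma_\lambda$,
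\begin{equation}\label{eqKer}
\ker\pi'\cap\cT_{\leq n}=\ker\pi_\sigma\cap\cT_{\leq n}.
\end{equation}
By \eqref{eqProd}, the restriction of $\pi_\sigma$ to $\cT_{\leq n}$ depends only on $\lambda_2,\ldots,\lambda_n$. So this construction will prove the theorem. For $n=1$ both sides of \eqref{eqKer} are zero.

Assume \eqref{eqKer} for $n-1$, call this common subspace $N$, and let $\sigma$ be the cocycle with the parameters chosen so far and $\lambda_s=0$ for $s\geq n$. Let $r\in I_n$ be homogeneous of $G$-degree $g$. Choose $\tilde r\in\ker\pi_\sigma$ with leading term $r$. It is unique modulo $N$, so
\[ \delta(r)=\pi'(\tilde r)\in H' \]
is well defined. The map $\delta$ is $G$-equivariant for conjugation. It vanishes on $VI_{n-1}+I_{n-1}V$, because such elements have lifts in $VN+NV$. Thus $\delta$ is defined on $R_n$.

The element $\Delta(\tilde r)-\tilde r\otimes1-g\otimes\tilde r$ lies in $\cT_{\leq n-1}\otimes\cT_{\leq n-1}$ and is killed by $\pi_\sigma\otimes\pi_\sigma$. It therefore lies in $N\otimes\cT_{\leq n-1}+\cT_{\leq n-1}\otimes N$, and it is also killed by $\pi'\otimes\pi'$. Hence $\delta(r)\in P_g$, so that
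\[ \delta(r)=\lambda_n(r)(1-g)+\pi'(v(r)),\qquad v(r)\in V_g . \]
We put $\lambda_n(r)=0$ when $g=1$. Then $\lambda_n$ is a $G$-invariant form on $R_n$, and $v:R_n\to V$ is a morphism of Yetter--Drinfeld modules. By assumption $v=0$.

Let $\sigma'$ be the cocycle obtained by using this value of $\lambda_n$. On $B\otimes B$, the difference $\sigma'-\sigma$ vanishes in lengths $<n$, and in length $n$ it is a Hochschild cocycle $f$ representing $\lambda_n$. Let $a,b\in B$ be homogeneous, of total length $n$ and total $G$-degree $g$. Formula \eqref{eqProd} gives
\[ a\cdot_{\sigma'}b-a\cdot_\sigma b=f(a,b)(1-g), \]
while the two products agree in smaller total length. So $\pi_{\sigma'}=\pi_\sigma$ on $\cT_{\leq n-1}$, and by \eqref{eqRel} we have $\pi_{\sigma'}(\tilde r)=\lambda_n(r)(1-g)$.

The elements $\tilde r-\lambda_n(r)(1-g)$ thus lie in both $\ker\pi'$ and $\ker\pi_{\sigma'}$. Their right translates by $G$, together with $N$, span the intersection of either kernel with $\cT_{\leq n}$. This is \eqref{eqKer} for $n$.
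\end{proof}

\section{Examples}

\subsection{Sweedler's Hopf algebra}

Here $\cC_0=\mathrm{Rep}(\mathbb Z/2)$ and $B=\CC[x]/\langle x^2\rangle$. There are two indecomposable semisimple $\cC_0$-module categories, and $\Hmix^2$ is one-dimensional for both inflations. Thm.\,\ref{thmClass} recovers the two families $\mathrm{vect}_\CC^\lambda$ and $\mathrm{svect}_\CC^\lambda$ of \cite[\S\S5.1--5.2]{FGSW}.

\subsection{A non-zero obstruction space}

Let $G=\langle g_1,g_2,g_3\rangle\cong(\mathbb Z/3)^3$ and let $\omega$ be a primitive third root of unity. Let $V$ have a basis $x_1,x_2,x_3$, with $x_b$ of $G$-degree $g_b$ and $g_a\cdot x_b=q_{ab}x_b$, where
\[ (q_{ab})=\begin{pmatrix}\omega&\omega^2&1\\ \omega&\omega&\omega\\ 1&\omega^2&\omega\end{pmatrix}. \]
Then $B$ is the quantum linear space with relations $x_a^3=0$ and $x_ax_b=q_{ab}x_bx_a$ for $a\neq b$. By \cite[\S4]{MPSW}, its cohomology has a basis of monomials in classes $\eta_a$ of degree $1$, each occurring at most once, and classes $\xi_a$ of degree $2$.

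The $\xi_a$ are $G$-invariant. So is $\eta_1\eta_2\eta_3$, because the product of each row of the matrix is $1$. For $\cM=\mathrm{vect}_\CC$ over $H^*\text{-}\mathrm{mod}$ we get $\dim\Hmix^2(\cM)=3$ and $\dim\Hmix^3(\cM)=1$. So Thm.\,\ref{introMod} cannot be explained by the vanishing of the obstruction space.

\subsection{The small quantum group of $\mathfrak{sl}_2$}

Let $q$ have odd order $\ell\geq3$. The Hopf algebra $u_q(\mathfrak{sl}_2)$ is a lifting of a bosonized quantum plane $H$, and the hypothesis of Thm.\,\ref{thmLift} holds. By \cite[\S4]{MPSW}, the cohomology of $H$ is the free $\CC[\xi_1,\xi_2]$-module with basis $1,\eta_1\eta_2$. Cor.\,\ref{corBetti} then gives the Poincar\'e series
\[ \sum_n\dim\mathrm{H}^n\bigl(u_q(\mathfrak{sl}_2),\CC\bigr)\,t^n=\frac{1+t^2}{(1-t^2)^2}. \]
This is the Hilbert series of the nilpotent cone with generators in degree $2$, in agreement with \cite{GK}.

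\subsection{Transpositions in symmetric groups}

Let $V$ be the Yetter--Drinfeld module over $S_n$ spanned by the transpositions which underlies the Fomin--Kirillov algebra. Deformations of the quadratic relations were studied for small $n$ in \cite{GM,HV}. Thm.\,\ref{thmCoc} shows that, for every $n$, each $S_n$-invariant linear form on the quadratic relations extends to a Hopf 2-cocycle on $\Nich(V)\#\CC S_n$. It is not necessary to know whether $\Nich(V)$ has further relations.

\subsection{The Nichols hypothesis is needed}

Take $\cB=\mathrm{vect}_\CC$ and $\Gamma=\mathrm{Id}$. Let $A$ be the enveloping algebra of the Heisenberg Lie algebra $\mathfrak h$, with $x,y$ in length $1$ and $z=[x,y]$ in length $2$. This graded Hopf algebra is generated in length $1$, but it is not a Nichols algebra. The cohomology of $\fg(A)$ is $\Lambda^{\geq1}\mathfrak h$ with the Schouten bracket, and
\[ [x\wedge y,\,x\wedge y]=\pm2\,x\wedge y\wedge z\neq0 . \]
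The infinitesimal twist $x\wedge y$ is thus obstructed, so Thm.\,\ref{thmCore} does not extend to all graded Hopf algebras.

\begin{thebibliography}{AAGMV}
\small

\bibitem[AAGMV]{AAGMV} N. Andruskiewitsch, I. Angiono, A. Garc\'ia Iglesias, A. Masuoka, C. Vay, {\em Lifting via cocycle deformation}, J. Pure Appl. Algebra \textbf{218} (2014), 684--703.

\bibitem[AS]{AS} N. Andruskiewitsch, H.-J. Schneider, {\em Pointed Hopf algebras}, in: New directions in Hopf algebras, MSRI Publ. \textbf{43}, Cambridge University Press, 2002, 1--68.

\bibitem[AG]{AG} I. Angiono, A. Garc\'ia Iglesias, {\em Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations}, Selecta Math. (N.S.) \textbf{25} (2019), Paper no.~5.

\bibitem[AKM]{AKM} I. Angiono, M. Kochetov, M. Mastnak, {\em On rigidity of Nichols algebras}, J. Pure Appl. Algebra \textbf{219} (2015), 5539--5559.

\bibitem[BB]{BB} A. Beilinson, J. Bernstein, {\em A proof of Jantzen conjectures}, Adv. Soviet Math. \textbf{16}, Part 1 (1993), 1--50.

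\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, {\em Factorizable sheaves and quantum groups}, Lecture Notes in Math. \textbf{1691}, Springer, 1998.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, {\em Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975), 245--274.

\bibitem[DR]{DR} V. Dolgushev, C. Rogers, {\em A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra \textbf{430} (2015), 260--302.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, {\em Tensor categories}, Math. Surveys Monogr. \textbf{205}, American Mathematical Society, 2015.

\bibitem[EO]{EO} P. Etingof, V. Ostrik, {\em Finite tensor categories}, Mosc. Math. J. \textbf{4} (2004), 627--654.

\bibitem[FGSW]{FGSW} M. Faitg, A.M. Gainutdinov, C. Schweigert, J.-O. Willprecht, {\em Deformations of mixed associators in module categories}, arXiv:2604.00837 (2026).

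\bibitem[Gal]{Gal} C. Galindo, {\em On braided and ribbon unitary fusion categories}, Canad. Math. Bull. \textbf{57} (2014), 506--510.

\bibitem[GM]{GM} A. Garc\'ia Iglesias, M. Mombelli, {\em Representations of the category of modules over pointed Hopf algebras over $S_3$ and $S_4$}, Pacific J. Math. \textbf{252} (2011), 343--378.

\bibitem[GV]{GV} A. Garc\'ia Iglesias, C. Vay, {\em Finite-dimensional pointed or copointed Hopf algebras over affine racks}, J. Algebra \textbf{397} (2014), 379--406.

\bibitem[GK]{GK} V. Ginzburg, S. Kumar, {\em Cohomology of quantum groups at roots of unity}, Duke Math. J. \textbf{69} (1993), 179--198.

\bibitem[GoM]{GoMi} W. Goldman, J. Millson, {\em The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988), 43--96.

\bibitem[HV]{HV} I. Heckenberger, L. Vendramin, {\em PBW deformations of a Fomin--Kirillov algebra and other examples}, Algebr. Represent. Theory \textbf{22} (2019), 1513--1532.

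\bibitem[KS]{KS} M. Kapranov, V. Schechtman, {\em Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. \textbf{16} (2020), 573--657.

\bibitem[KW]{KW} T. Karada\u{g}, S. Witherspoon, {\em Lie brackets on Hopf algebra cohomology}, Pacific J. Math. \textbf{316} (2022), 395--407.

\bibitem[Man]{Man} M. Manetti, {\em Lie methods in deformation theory}, Springer Monogr. Math., Springer, 2022.

\bibitem[MPSW]{MPSW} M. Mastnak, J. Pevtsova, P. Schauenburg, S. Witherspoon, {\em Cohomology of finite-dimensional pointed Hopf algebras}, Proc. Lond. Math. Soc. \textbf{100} (2010), 377--404.

\bibitem[Mas]{Mas} A. Masuoka, {\em Defending the negated Kaplansky conjecture}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3185--3192.

\bibitem[Mei]{Meir} E. Meir, {\em Hopf cocycle deformations and invariant theory}, Math. Z. \textbf{294} (2020), 1355--1395.

\bibitem[Mom]{Mom} M. Mombelli, {\em Module categories over pointed Hopf algebras}, Math. Z. \textbf{266} (2010), 319--344.

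\bibitem[NSS]{NSS} D. Nakamura, T. Shibata, K. Shimizu, {\em Exact module categories over $\mathrm{Rep}(u_q(\mathfrak{sl}_2))$}, arXiv:2503.21265 (2025).

\bibitem[Sai1]{Sai1} M. Saito, {\em Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[Sai2]{Sai2} M. Saito, {\em Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\end{thebibliography}

\end{document}
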